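# Cusp Universality for Real Symmetric Random Matrices without Flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalue statistics at a cusp of the density of states are universal for real symmetric random matrices with independent entries, or independent blocks of bounded size, with no lower bound on the individual variances. The flatness and fullness conditions of earlier works are replaced by a connectivity condition. This admits variance profiles with zero blocks, Gram matrices, and indecomposable linear pencils in Wigner matrices. The limit is approached at the rate $N^{-1/4+\epsilon}$, which also improves the known result for flat profiles. The proof is self-contained and does not use Dyson Brownian motion. It rests on a local law obtained by revealing the rows in random order, and on an interpolation of Gaussian ensembles whose derivative is cancelled by loop equations.

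## 1. Introduction

Let $H$ be a large real symmetric matrix whose entries are independent up to symmetry and have variances $O(1/N)$. According to the Wigner–Dyson–Mehta conjecture, the statistics of its individual eigenvalues should reflect only the symmetry class and the local shape of the density of states. For mean-field models three shapes occur [2, 3]. The density may be positive, it may vanish like a square root at an edge, or it may vanish like a cubic root at a cusp, where two bands meet.

The cusp statistics were found by Brézin and Hikami for a deformed GUE [7]. Their universality for Wigner-type matrices was proved by Erdős, Krüger and Schröder in the complex class [13], and by Cipolloni, Erdős, Krüger and Schröder in the real class [10]. Erdős, Henheik and Riabov extended it to correlated entries [12].

All three universality proofs require a lower bound on every variance. For independent entries this is *flatness*, $\operatorname{Var}h_{ab}\ge c/N$, and for correlated entries it is *fullness*. The bound is built into the three-step strategy, which splits off a small GOE or GUE component and then studies Dyson Brownian motion. It fails for a band profile of width $cN$, for the symmetrisation of a rectangular matrix, and for Kronecker matrices [4] as simple as
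$$\begin{pmatrix}W_1&1\\ 1&W_2\end{pmatrix},\tag{1.1}$$
where $W_1,W_2$ are independent Wigner matrices. The density of (1.1) has a cusp at the origin.

In other spectral regimes this barrier has recently been crossed. Guionnet, Huang and Wang proved bulk universality for polynomials of Wigner matrices, using irreducibility in place of flatness [14]. They rely on the characterisation of the sine and Airy processes by Bourgade and Huang [6], which does not cover the cusp. Edges of matrices with a stochastic variance profile are treated in [20].

In this paper we prove cusp universality in the real class under a connectivity condition alone, in place of flatness. For independent entries the condition says that $S+S^2+\dots+S^L$ is flat for some fixed $L$, where $S$ is the matrix of variances. We also replace the unspecified small power in the error term of [10] by $N^{-1/4+\epsilon}$. The proof uses no earlier local law or universality theorem.

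The first obstacle is the local law. At a cusp the Dyson equation is too unstable for the usual fluctuation averaging, and the remedies in [12, 13] use the lower bound on the variances. We reveal the rows of $H$ in random order and replace the missing rows by their self-energy. This is a discrete form of the method of characteristics [12, 17, 22], and it applies directly to non-Gaussian entries. Complete positivity gives the exact growth rate of errors along this flow, in the spirit of the contraction argument of [16]. No stability analysis is needed for this step.

The second obstacle is the absence of a GOE component. We replace the rows by Gaussian ones, as in [21], and then deform the covariance all the way to that of the GOE. Long interpolations of this kind were used at edges by Lee and Schnelli [19] and at critical points of non-Hermitian matrices in [9]. Loop equations enter such comparisons in [18]. Here the derivative along the interpolation is a priori of size $N^{1/2}$, so three successive orders in $N^{-1/4}$ must cancel. We obtain these cancellations from an algebraic version of the replica formalism [8, 11]. Modulo the loop equations, the replica matrix solves the Dyson equation, and the cancellations reduce to a Taylor expansion of that equation.

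**Notations and conventions.** We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on the constants in the assumptions, and $x\sim y$ if $x\lesssim y\lesssim x$. The same notation is used for Hermitian matrices. An event has *very high probability* if its complement has probability $O(N^{-p})$ for every $p$. We write $X\prec y$ or $X=O_\prec(y)$ if $\|X\|\le N^\xi y$ with very high probability for every $\xi>0$. Throughout, $N$ is large and
$$\theta:=N^{-1/4}.$$

Matrices of size $KN$ are viewed as $N\times N$ arrays of $K\times K$ blocks, with $K$ fixed. The algebra of complex block diagonal matrices $Y=(Y_a)$ is denoted by $\mathcal A$. We set $\langle Y\rangle=N^{-1}\operatorname{Tr}Y$, $\|Y\|_2=\langle Y^*Y\rangle^{1/2}$, $\|Y\|_F=(\operatorname{Tr}Y^*Y)^{1/2}$ and $\|Y\|_{\max}=\max_{a,b}\|Y_{ab}\|$.

For a row $w$ of independent centred blocks with $L^p$ norms $O_p(N^{-1/2})$ and a deterministic matrix $\Gamma$, we use the standard bound
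$$\|w\Gamma w^T-\mathbb E\,w\Gamma w^T\|_{L^p}\le C_pN^{-1}\|\Gamma\|_F .\tag{1.2}$$
It follows from decoupling and the Marcinkiewicz–Zygmund inequality, see [5].

## 2. Main results

Let $H=A+W$, where $A\in\mathcal A$ is real symmetric and deterministic. The blocks $w_{ab}=w_{ba}^T$ of $W$ are real, centred, and independent for $a\le b$. Entries within a block may be arbitrarily dependent. Wigner-type matrices are the case $K=1$. The *self-energy* is
$$\mathcal S[Y]_a=\sum_b\mathcal S_{ab}[Y_{bb}],\qquad \mathcal S_{ab}[X]=\mathbb E\,w_{ab}Xw_{ab}^T .$$
We require the second identity only for $a\ne b$. For $\mathcal S_{aa}[X]$ one may take $\mathbb E\,vXv^T$ with any real random block $v$ that has the law of $v^T$ and satisfies $\mathbb E\|v\|^2\lesssim1/N$. The map $\mathcal S$ is completely positive, and for $X,Y\in\mathcal A$ it satisfies $\langle X\mathcal S[Y]\rangle=\langle\mathcal S[X]Y\rangle$ and $\|\mathcal S[Y]\|\lesssim\langle|Y|\rangle$.

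For $Z\in\mathcal A$ with $\operatorname{Im}Z>0$, the *Dyson equation*
$$M^{-1}=A-Z-\mathcal S[M]\tag{2.1}$$
has exactly one solution $M=M(Z)\in\mathcal A$ with $\operatorname{Im}M>0$ [16]. For scalar $z$ in the upper half plane $\mathbb H$, $M(z)$ is the Stieltjes transform of a positive matrix-valued measure [3]. In particular,
$$\|M'(z)\|\le\|\operatorname{Im}M(z)\|/\operatorname{Im}z.\tag{2.2}$$
The measure $\varrho$ with Stieltjes transform $\langle M\rangle$ is the *self-consistent density of states*. All data may depend on $N$, but the constants in the following assumptions may not.

**Assumption A (Moments).** We have $\|A\|\le C$ and $\mathbb E\|w_{ab}\|^p\le C_pN^{-p/2}$ for all $p$.

**Assumption B (Physical cusp).** There is $\mathfrak c\in[-C,C]$ such that for $N^{-3/4}\le\eta\le1$,
$$\|M(\mathfrak c+i\eta)\|\le C,\qquad c\,\eta^{1/3}\le\langle\operatorname{Im}M(\mathfrak c+i\eta)\rangle\le C\eta^{1/3}.$$

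**Assumption C (Connectivity).** Let $M_0=M(\mathfrak c+iN^{-3/4})$ and $\Phi[Y]=M_0\mathcal S[Y]M_0^*$. For some fixed $L$,
$$\Phi[Y]+\Phi^2[Y]+\dots+\Phi^L[Y]\ge c\langle Y\rangle\qquad\text{for all }Y\in\mathcal A,\ Y\ge0.$$

**Remark 2.1.** Let $K=1$ and let $S$ be the matrix of variances. The entries of $M_0$ have modulus $\sim1$ by (2.1). Assumption C is therefore equivalent to
$$(S+S^2+\dots+S^L)_{ab}\gtrsim1/N.$$
Flatness is the case $L=1$, and Assumptions A–C hold in the setting of [10]. The condition also allows the primitive profiles of [1] and bipartite profiles. The latter describe the singular values of rectangular matrices, that is, Gram matrices. Some connectivity is necessary, since the direct sum of two independent models produces a superposition of two processes.

Assumption B allows exact cusps, gaps of length $O(N^{-3/4})$ and local minima of height $O(N^{-1/4})$. Their parameters are read off from the inverse function of $\langle M\rangle$.

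**Proposition 2.2.** *Under Assumptions A–C there are $m_*\in\mathbb R$ and a bounded analytic function $z(m)$ on a disc $|m-m_*|\le c$, real on the real axis, such that $\langle M(z(m))\rangle=m$ whenever $m,z(m)\in\mathbb H$. Moreover,*
$$z(m_*+m)=\mathfrak b+\frac{\alpha}{\gamma^2N^{1/2}}\,m-\frac{m^3}{\gamma^4}+O(|m|^4),\tag{2.3}$$
*where $|\mathfrak b-\mathfrak c|\lesssim N^{-3/4}$, $\gamma\sim1$ and $|\alpha|\lesssim1$.*

If $\alpha=0$, then $\varrho(\mathfrak b+x)\approx\frac{\sqrt3}{2\pi}\gamma^{4/3}|x|^{1/3}$. A positive $\alpha$ corresponds to a gap of length $4(\alpha/3)^{3/2}/(\gamma N^{3/4})$ to leading order. A negative $\alpha$ corresponds to a minimum of height $\gamma|\alpha|^{1/2}/(\pi N^{1/4})$. These are the conventions of [10].

Let $\lambda_i$ be the eigenvalues of $H$ and put
$$x_i=\gamma N^{3/4}(\lambda_i-\mathfrak b).$$

**Theorem 2.3.** *There is a family of point processes $(\mathcal P_\alpha)_{\alpha\in\mathbb R}$ on $\mathbb R$, with locally finite correlation measures $p_{k,\alpha}$, with the following property. If $H$ satisfies Assumptions A–C, then for all $\epsilon>0$, all real $h\in C_c^\infty(\mathbb R)$ and all $F\in C_c^\infty(\mathbb R^k)$,*
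$$\mathbb E\exp\Big(i\sum_jh(x_j)\Big)=\mathbb E\exp\Big(i\sum_{x\in\mathcal P_\alpha}h(x)\Big)+O(N^{-1/4+\epsilon}),\tag{2.4}$$
$$\mathbb E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}F(x_{j_1},\dots,x_{j_k})=\int F\,dp_{k,\alpha}+O(N^{-1/4+\epsilon}).\tag{2.5}$$
*The implicit constants depend only on $\epsilon$, the test function, $K$, and the constants in the assumptions.*

**Remark 2.4.** (i) We construct $\mathcal P_\alpha$ as the limit, along even $n$, of $n^{3/4}$ times the spectrum of
$$U_\alpha^{(n)}=\operatorname{diag}(1_{n/2},-1_{n/2})+\sqrt{1-\alpha n^{-1/2}}\;\mathrm{GOE}_n,\tag{2.6}$$
where $\mathrm{GOE}_n$ has off-diagonal variance $1/n$. This is the reference ensemble of [10]. Hence $p_{k,\alpha}$ is the real Pearcey correlation function $p^{\mathrm{GOE}}_{k,\alpha}$ defined there.

(ii) The quartic term in (2.3) has relative size $N^{-1/4}$ on the scale of the eigenvalue spacing. We therefore expect the exponent $1/4$ to be optimal, but we do not prove this.

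(iii) We do not treat complex entries. We also do not treat the general expectations and long-range correlations that [12] allows under fullness.

For linear pencils, Assumption C follows from an algebraic condition. A pencil $B_0+\sum_jB_jx_j$ of size $K\ge2$ is *indecomposable* [15] if there are no nonzero subspaces $U,V\subset\mathbb C^K$ with $\dim U+\dim V=K$ and $U\perp B_jV$ for all $j\ge0$. The following corollary is proved in Appendix A.

**Corollary 2.5.** *Let $H=B_0\otimes1+\sum_{j=1}^gB_j\otimes W_j$. Here the $B_j$ are fixed real symmetric matrices, and the $W_j$ are independent real Wigner matrices with off-diagonal variance $1/N$ and moments as in Assumption A. Suppose that*
$$\varrho(\mathfrak c+x)=(1+o(1))\frac{\sqrt3}{2\pi}\gamma^{4/3}|x|^{1/3}\qquad(x\to0)$$
*for some $\gamma>0$, and that $B_0-\mathfrak c+\sum_jB_jx_j$ is indecomposable. Then (2.4) and (2.5) hold with $\mathfrak b=\mathfrak c$ and $\alpha=0$.*

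For example, this applies to (1.1) with $\mathfrak c=0$ and $\gamma=2^{3/4}$.

## 3. Comparison of characteristic polynomials

Fix a small $\epsilon>0$. Constants $C$ in exponents $N^{C\epsilon}$ do not depend on $\epsilon$. Let
$$\Omega=\{z\in\mathbb C:\ |z|\le N^\epsilon\theta^3,\ |\operatorname{Im}z|\ge N^{-\epsilon}\theta^3\}.$$
A purely imaginary measure $\nu$ on $\Omega$ is *admissible* if it is invariant under $z\mapsto\bar z$, has total variation at most $N^\epsilon$, and satisfies
$$\int d\nu=\int z\,\nu(dz)=0.\tag{3.1}$$
For real symmetric matrices $H$ and $D>0$, put
$$\Delta_\nu(H,D)=\exp\Big(-\frac12\int\log|\det(H-zD)|\,\nu(dz)\Big).$$
Then $|\Delta_\nu|=1$. By (3.1), $\Delta_\nu$ is unchanged by a *congruence* $(H,D)\mapsto(T^THT,T^TDT)$ with $T\in\mathcal A$ real and invertible.

**Proposition 3.1.** *Let $H$ satisfy Assumptions A–C, or let $H=U_\alpha^{(N)}$ with $\mathfrak b=0$, $\gamma=1$ and $|\alpha|\lesssim1$. With very high probability at most $N^{C\epsilon}$ of the $x_j$ lie in $[-N^\epsilon,N^\epsilon]$. For every admissible $\nu$ and every even $n\in[N,4N]$,*
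$$\Big|\mathbb E\Delta_\nu(H-\mathfrak b,\gamma^{-1})-\mathbb E\Delta_\nu\big(U_\alpha^{(n)},(N/n)^{3/4}\big)\Big|\le N^{C\epsilon}\theta.$$

*Proof of Theorem 2.3.* Put $\Lambda=N^{\epsilon/10}$. Let $h$ be real, supported in a fixed interval, with $\|h^{(j)}\|_\infty\le C_j\Lambda^j$ for all $j$. Let $\chi\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$, and define
$$\tilde h(x+iy)=\chi(\Lambda y)\sum_{j=0}^{J}\frac{(-1)^jy^{2j}}{(2j)!}h^{(2j)}(x).$$
The measure $\sigma=(2\pi)^{-1}\nabla^2\tilde h\,d^2\zeta$ annihilates $1$ and $\zeta$. It satisfies $\int\log|x-\zeta|\,\sigma(d\zeta)=h(x)$ for real $x$, and its density is $O(\Lambda^2|\Lambda y|^{2J})$.

For large $J$ this density is at most $N^{-10}$ in the strip $|y|<N^{-\epsilon}$. Delete that part of $\sigma$, and restore the two moment conditions by symmetric atoms of size $O(N^{-10})$ at $\pm i$ and $1\pm i$. The logarithmic potential changes by $O(N^{-10})$, uniformly on $\mathbb R$. Now multiply by $-2i$ and push forward under $\zeta\mapsto\theta^3\zeta$. This gives an admissible $\nu$ with
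$$\Delta_\nu(H-\mathfrak b,\gamma^{-1})=\exp\Big(i\sum_jh(x_j)\Big)+O(N^{-9}).$$
The same holds for the reference ensemble. By Proposition 3.1, the left sides of (2.4) for $H$ and for $U_\alpha^{(n)}$ differ by at most $N^{C\epsilon}\theta$.

Next let $X_l=\sum_jh_l(x_j)$ for $l\le k$, with $h_l$ as above. With very high probability $|X_l|\le R$ for some $R=N^{C\epsilon}$, and always $|X_l|\lesssim N$. Choose $\varphi\in C_c^\infty$ with $\varphi(x)=x$ on $[-1,1]$. Up to a negligible error, $\mathbb E\prod_lX_l=R^k\,\mathbb E\prod_l\varphi(X_l/R)$. Write $\varphi$ as a Fourier integral. Frequencies $|t_l|>R$ are negligible, and for the others the previous bound applies to $\sum_lt_lh_l/R$. Thus $\mathbb E\prod_lX_l$ agrees for the two ensembles up to $N^{C_k\epsilon}\theta$.

Expand a general $F$ in a Fourier series on a large cube, multiplied by a product of cutoff functions. Frequencies above $\Lambda$ are negligible, so the comparison extends to $F$. Inclusion–exclusion then gives it for sums over distinct indices.

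Apply these comparisons first to $H=U_\alpha^{(N)}$ and sum over dyadic $N$. The left sides of (2.4) and (2.5) converge at the rate $N^{C_k\epsilon}\theta$, locally uniformly in $\alpha$. In particular all moments of local counts are bounded, so the point processes are tight. The limit in (2.4) identifies a unique limiting process $\mathcal P_\alpha$. By uniform integrability, the limit in (2.5) is given by its correlation measure. Comparing a general $H$ with $U_\alpha^{(n)}$ completes the proof, since $\epsilon$ is arbitrary. ∎

## 4. Analysis of the Dyson equation near the cusp

Write (2.1) as $\mathcal Z(M)=Z$, where
$$\mathcal Z(Q)=A-Q^{-1}-\mathcal S[Q],\qquad \mathcal L_Q[\delta]:=\mathcal Z'(Q)[\delta]=Q^{-1}\delta Q^{-1}-\mathcal S[\delta].$$
The operator $\mathcal L_Q$ is symmetric for the bilinear form $\langle XY\rangle$. A congruence replaces $Z$ by $T^TZT$ and $M$ by $T^{-1}M(T^T)^{-1}$. Taking imaginary parts in (2.1) gives, for $P=\operatorname{Im}M$,
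$$P=M(\operatorname{Im}Z+\mathcal S[P])M^*=M^*(\operatorname{Im}Z+\mathcal S[P])M.\tag{4.1}$$

### 4.1. Normal form

The following normalisation is modelled on the balanced polar decomposition of [3]. Let $s$ and $f$ be real diagonal matrices with $s^2=1$, $f\sim1$ and $\langle f^2\rangle=1$. Put $\mathcal L=\mathcal L_s$ and $\Pi[\delta]=\delta-f\langle f\delta\rangle$. Let $\mathcal L_\perp$ be the restriction of $\Pi\mathcal L$ to the range of $\Pi$.

**Definition 4.1.** Let $H=s+\mathcal S[s]+W$ satisfy Assumption A, and let $D\in\mathcal A$ be real symmetric with $D\sim1$. The pair $(H,D)$ is in *normal form* if
$$\|\mathcal L[f]\|+|\langle sf^3\rangle|\lesssim\theta^2,\qquad\|\mathcal L_\perp^{-1}\|\lesssim1,\tag{4.2}$$
and if $\kappa\gtrsim1$. Here
$$X=\mathcal L_\perp^{-1}\Pi[sf^2],\qquad\kappa=2\langle sf^2X\rangle-\langle f^4\rangle,\qquad\omega=\langle f\mathcal L[f]\rangle,\qquad d=\langle fD\rangle.$$
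The *parameters* of the pair are
$$\hat\gamma=d\kappa^{-1/4},\qquad\hat\alpha=\theta^{-2}\omega\kappa^{-1/2}.\tag{4.3}$$

**Lemma 4.2.** *If (4.2) holds, then $\|\mathcal S\|_{2\to2}\le1+C\theta^2$ on $\mathcal A$, and*
$$\mathcal S[X]=sXs-sf^2+O(\theta^2),\qquad\kappa=\|X\|_2^2-\|\mathcal S[X]\|_2^2+O(\theta^2).\tag{4.4}$$

*Proof.* The map $\mathcal S$ preserves positivity and $\mathcal S[f]\le(1+C\theta^2)f$. Its spectral radius is therefore at most $1+C\theta^2$, and it is self-adjoint for $\|\cdot\|_2$. By (4.2), $\mathcal L[X]=sf^2+O(\theta^2)$, which is the first identity. Since $X$ is real symmetric, taking squared norms gives the second. ∎

The equation $\mathcal Z(s+\delta)=zD$ is equivalent to the vanishing of
$$\mathcal R(\delta,z):=\big[(A-zD-\mathcal S[s+\delta])(s+\delta)-1\big]s=\mathcal L[\delta]-\mathcal S[\delta]\delta s-zD(1+\delta s).\tag{4.5}$$
With $q=\langle f\delta\rangle$, we have for all $\delta$ and $z$ the identities
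$$\delta=qf+\mathcal L_\perp^{-1}\Pi\big[\mathcal R-q\mathcal L[f]+\mathcal S[\delta]\delta s+zD(1+\delta s)\big],\tag{4.6}$$
$$d\,z=-\langle f\mathcal R\rangle+\langle\mathcal L[f]\delta\rangle-\langle f\mathcal S[\delta]\delta s\rangle-z\langle fD\delta s\rangle.\tag{4.7}$$

Assign order one to $\delta$ and $\theta$, and order three to $z$. Write $O_j$ for terms of order at least $j$, and suppose that $\mathcal R=0$. One substitution of (4.6) gives $\delta=qf+O_2$, and hence $\mathcal S[\delta]\delta s=q^2sf^2+O_3$. Inserting this in (4.6) gives $\delta=qf+q^2X+O_3$. By (4.2) and (4.4),
$$\langle f\mathcal S[\delta]\delta s\rangle=q^3\big(\langle sf^2X\rangle+\langle sf^2\mathcal S[X]\rangle\big)+O_4=\kappa q^3+O_4.$$
Together with (4.7), this yields
$$\delta=qf+q^2X+O_3,\qquad d\,z=\omega q-\kappa q^3+O_4.\tag{4.8}$$
The calculation never commutes two entries of $\delta$, or an entry of $\delta$ with $z$. We will use this in Section 7.

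**Lemma 4.3.** *Let $(H,D)$ be in normal form and let $\eta=N^\epsilon\theta^3$. Then $M=M(i\eta D)$ satisfies $\|M-s\|\lesssim\eta^{1/3}$, and both $\operatorname{Im}M$ and $\mathcal S[\operatorname{Im}M]$ are $\sim\eta^{1/3}$.*

*Proof.* By (4.2) and $d\sim1$, the derivative of $\mathcal R$ in $(\Pi[\delta],z)$ at the origin has a bounded inverse. The equation $\mathcal R=0$ thus has an analytic solution $(\delta(q),z(q))=O(|q|)$ for $|q|\le c$.

Read $O_j$ as $O((|q|+\theta)^j)$. Applying (4.7), (4.6) and (4.7) in turn gives $z=O_2$, then $\Pi[\delta]=O_2$, then $z=O_3$. So (4.8) holds along this curve. By Rouché's theorem, $z(q)=i\eta$ for some $q=i(d\eta/\kappa)^{1/3}(1+o(1))$. At this point $\operatorname{Im}\delta=(1+o(1))f\operatorname{Im}q>0$, and $M=s+\delta$ by uniqueness. Finally, $\mathcal S[f]\sim1$. ∎

### 4.2. Reduction to normal form

**Lemma 4.4.** *Under Assumptions A–C, the pair $(H-\mathfrak b,\gamma^{-1})$ is congruent to a pair in normal form with $\hat\gamma=1+O(\theta^2)$ and $\hat\alpha=\alpha+O(\theta^2)$.*

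*Proof of Proposition 2.2 and Lemma 4.4.* By (4.1) and Assumption B, $\|\operatorname{Im}M(\mathfrak c+i\eta)\|\lesssim\eta^{1/3}$. Integrating (2.2) gives
$$\|M(\mathfrak c+i\eta)-\operatorname{Re}M_0\|\lesssim\eta^{1/3},\qquad\theta^3\le\eta\le1.\tag{4.9}$$
The matrix $M_0$ is symmetric by uniqueness, and $M_0^{-1}$ is bounded by (2.1). Let $R=\operatorname{Im}M_0/\langle\operatorname{Im}M_0\rangle$. By (4.1), $0\le R-\Phi[R]\lesssim\theta^2$. In particular $R\ge\Phi^l[R]$ for all $l$, so Assumption C gives $R\sim1$.

*Step 1: there is only one unstable direction.* Let $\delta\in\mathcal A$ be Hermitian. Choose $r\in\mathbb R$ such that $Y=\delta-rR$ is positive semidefinite and singular, and put $e=\|Y-\Phi[Y]\|$. Then $|r|\lesssim\|\delta\|$ and $\Phi^l[Y]=Y+O(e)$ for $l\le L$. Assumption C gives $LY\ge c\langle Y\rangle-Ce$. Since $Y$ is singular, $\langle Y\rangle\lesssim e$. It follows that $\|Y\|\le\|\Phi[Y]\|+e\lesssim e$.

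If $\|Q-M_0\|\lesssim\theta$, then $Q\mathcal L_Q[\delta]Q=\delta-\Phi[\delta]+O(\theta\|\delta\|)$. Splitting a general $\delta\in\mathcal A$ into Hermitian parts, we obtain
$$\operatorname{dist}(\delta,\mathbb CR)\lesssim\|\mathcal L_Q[\delta]\|+\theta\|\delta\|,\qquad\|\mathcal L_Q[R]\|\lesssim\theta.\tag{4.10}$$

*Step 2: the inverse function.* Consider the map $(Q,z)\mapsto(\mathcal Z(Q)-z,\langle Q\rangle)$ at the real point $(\operatorname{Re}M_0,\mathfrak c)$, where its first component is $O(\theta)$. Its derivative has a bounded inverse. Indeed, suppose that $\mathcal L_Q[\delta]-z=u$. Pairing with $R$ gives $|z|\lesssim\|u\|+\theta\|\delta\|$, and then (4.10) gives $\|\delta\|\lesssim\|u\|+|\langle\delta\rangle|$.

By the inverse function theorem, the solutions of $\mathcal Z(Q)=z$ in a neighbourhood of fixed size form a bounded analytic curve $(Q(m),z(m))$. It is parametrised by $m=\langle Q\rangle$ in a disc around $m_0=\operatorname{Re}\langle M_0\rangle$. By local uniqueness, $z(m)$ is real and $Q(m)$ is real symmetric for real $m$.

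By (4.9), the curve contains $M(\mathfrak c+i\eta)$ for $\theta^3\le\eta\le c$. The corresponding parameter $m_\eta$ satisfies $|m_\eta-m_0|\sim\eta^{1/3}$. Write
$$z(m_0+m)-\mathfrak c=\sum_{j=0}^3c_jm^j+O(|m|^4).$$
Take $\eta=B^j\theta^3$ for $0\le j\le3$, with a large constant $B$. The four points $(m_\eta-m_0)/\theta$ are bounded and separated, so Lagrange interpolation gives $|c_j|\lesssim\theta^{3-j}$. Taking $\eta/\theta^3$ to be a still larger constant gives $|c_3|\gtrsim1$.

Hence $z''$ has a real zero $m_*=m_0+O(\theta)$. At this point
$$\mathfrak b:=z(m_*)=\mathfrak c+O(\theta^3),\qquad|z'(m_*)|\lesssim\theta^2,\qquad|z'''(m_*)|\sim1.$$
Since $\mathcal L_Q[Q']=z'$ and $\langle Q'\rangle=1$, (4.10) gives $Q'(m_*)=R+O(\theta)\sim1$. After shrinking the disc, $\operatorname{Im}Q(m)>0$ for $m\in\mathbb H$. So $Q(m)=M(z(m))$ whenever also $z(m)\in\mathbb H$.

*Step 3: the congruence.* Diagonalise $Q(m_*)$ and the positive matrix $Q'(m_*)$ simultaneously, block by block. This gives a congruence with $\|T\|+\|T^{-1}\|\lesssim1$ that turns $Q(m_*)$ into $s$ and $Q'(m_*)$ into a multiple of $f$. With $D=T^TT$, that multiple is $f/d$.

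Put $m=m_*+dq$. For the transform of $H-\mathfrak b$ the curve becomes
$$\mathcal Z(s+qf+q^2Q_2+q^3Q_3+\cdots)=(z_1q+z_3q^3+\cdots)D,$$
where $z_1=d\,z'(m_*)$ and $z_3=d^3z'''(m_*)/6$. The constant term says that the expectation of the transformed matrix is $s+\mathcal S[s]$. The next three orders are
$$\mathcal L[f]=z_1D,\qquad\mathcal L[Q_2]=sf^2,\qquad\mathcal L[Q_3]-fQ_2s-sQ_2f+f^3=z_3D.$$
The first equation, and the second paired with $f$, give the first bound in (4.2). The second bound in (4.2) follows from (4.10). Consequently $\Pi[Q_2]=X+O(\theta^2)$.

Pairing the third equation with $f$ gives $\kappa=-z_3d+O(\theta^2)$, so $|\kappa|\sim1$. By Lemma 4.2, $\kappa\ge-C\theta^2$. Therefore $\kappa\sim1$ and $z'''(m_*)<0$, which proves (2.3). Moreover,
$$\kappa/d^4=\gamma^{-4}+O(\theta^2),\qquad\omega/d^2=z'(m_*)=\theta^2\alpha\gamma^{-2}.$$
Dividing $D$ by $\gamma$ finishes the proof. ∎

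## 5. Local law along the minor flow

In the next proposition $A\in\mathcal A$ is any real symmetric matrix, with no bound on its norm. The matrix $W$ satisfies the moment bounds of Assumption A.

**Proposition 5.1.** *Let $0<\eta\le\rho\le1$ and $N\eta\rho\ge N^\epsilon$. Let $Z\in\mathcal A$ with $\operatorname{Im}Z\ge\eta$. Suppose that $M=M(Z)$ and $P=\operatorname{Im}M$ satisfy*
$$\|M\|\lesssim1,\qquad\|P\|\lesssim\rho,\qquad\mathcal S[P]\gtrsim\rho.$$
*Then $G=(H-Z)^{-1}$ satisfies*
$$\|\mathcal S[G-M]\|\prec\frac1{N\eta},\qquad\|M^{-1}(G-M)M^{-1}\|_{\max}\prec\sqrt{\frac\rho{N\eta}}.$$

*Proof.* Order the indices uniformly at random, independently of $W$. Let $1_n\in\mathcal A$ be the projection onto the first $n$ blocks in this order, and let $1_n^c=1-1_n$. Put
$$Z_n=Z+\mathcal S[1_n^cM],\qquad Y_n=\mathcal S[G_n-1_nM],$$
where $G_n$ is the inverse of $1_n(H-Z_n)1_n$ on the range of $1_n$, extended by zero. Thus $Y_0=0$ and $G_N=G$. We use the filtration generated by the first $n$ indices and the corresponding minor of $W$. Set
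$$\eta_n=\eta+\rho\Big(1-\frac nN\Big),\qquad\Psi_n=\sqrt{\frac\rho{N\eta_n}}.$$
Then $N^{-1/2}\lesssim\Psi_n\le N^{-\epsilon/2}\rho$ and $(N\eta_n)^{-1}\le N^{-\epsilon/2}\Psi_n$.

*Step 1: a stopping time.* Hoeffding's inequality for sampling without replacement gives
$$\mathcal S[1_n^cP]=(1-n/N)\mathcal S[P]+O_\prec\big(\rho\sqrt{N-n}/N\big).$$
The error is $O_\prec(\eta_n\Psi_n)$. So with very high probability $\operatorname{Im}Z_n\ge c\eta_n$ for all $n$. Fix $0<\xi<\epsilon/2$. Let $\tau$ be the first $n$ at which this inequality fails or $\|Y_n\|>N^\xi/(N\eta_n)$.

For $n<\tau$ we have $\|Y_n\|\le\Psi_n$, and
$$\rho\langle\operatorname{Im}G_n\rangle\lesssim\langle\mathcal S[P]\operatorname{Im}G_n\rangle=\big\langle P(\mathcal S[1_nP]+\operatorname{Im}Y_n)\big\rangle\lesssim\rho^2.$$
Since $\operatorname{Im}G_n=G_n(\operatorname{Im}Z_n)G_n^*=G_n^*(\operatorname{Im}Z_n)G_n$, it follows that
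$$\|G_n\|\lesssim\eta_n^{-1},\qquad\|G_n\|_F\lesssim N\Psi_n.\tag{5.1}$$
We combine (5.1) below with the bound $\|\mathcal S[\Gamma\Gamma']\|\lesssim N^{-1}\|\Gamma\|_F\|\Gamma'\|_F$.

*Step 2: adding one row.* Let $n<\tau$. Let $j$ be the next index, and let $w$ be the $j$-th block row of $W$ restricted to the first $n$ indices. For a $K\times K$ matrix $B$, define $\mathcal S^j[B]=(\mathcal S_{aj}[B])_a\in\mathcal A$. This has norm $O(\|B\|/N)$, and $Z_n-Z_{n+1}=\mathcal S^j[M_j]$.

Let $G'$ be the inverse of $1_n(H-Z_{n+1})1_n$. Since $G'=G_n-G_n\mathcal S^j[M_j]G'$, it also satisfies (5.1). Moreover $\|G'-G_n\|_F\lesssim\Psi_n/\eta_n$ and $\|\mathcal S[G'-G_n]\|\lesssim\Psi_n^2$.

By Schur's formula, the old part of $G_{n+1}$ is $G'+G'w^TgwG'$, where the new diagonal block is
$$g=\big(A_j+w_{jj}-(Z_{n+1})_j-wG'w^T\big)^{-1}.$$
Put $y=wG'w^T-\mathcal S[G']_j-w_{jj}$. This is conditionally centred, and $y\prec\Psi_n$ by (1.2). By (2.1), $g^{-1}=M_j^{-1}-(Y_n)_j-y+O(\Psi_n^2)$. Hence
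$$g=M_j+M_j\big((Y_n)_j+y\big)M_j+O_\prec(\Psi_n^2).\tag{5.2}$$

Define
$$\mathcal B_n[V]=V+\mathcal S[G_nVG_n],\qquad\Xi[B]=\mathcal S\big[G'(w^TBw-\mathcal S^j[B])G'\big].$$
Then $\|\mathcal B_n\|\lesssim\rho/\eta_n$. The entries of $\Xi$ are centred quadratic forms in $w$, with matrices $G'\Gamma G'$ where $\|\Gamma\|\lesssim1/N$. By (1.2) and (5.1), their conditional $L^p$ norms are $O(\Psi_n/(N\eta_n))$.

Insert (5.2) in the exact formula
$$Y_{n+1}-Y_n=\mathcal S[G'-G_n]+\mathcal S[G'w^TgwG']+\mathcal S^j[g-M_j].$$
The terms $\mp\mathcal S[G'\mathcal S^j[M_j]G']$ from the first two summands cancel, and we obtain
$$Y_{n+1}-Y_n=\mathcal B_n\mathcal S^j[M_j(Y_n)_jM_j]+\mathcal B_n\mathcal S^j[M_jyM_j]+\Xi[M_j]+O_\prec\Big(\frac{\Psi_n^2}{N\eta_n}\Big).$$
The entries of the three explicit terms have conditional $L^p$ norms $O(\Psi_n/(N\eta_n))$. The second and third terms are centred. Since $j$ is uniform among the remaining indices, the first has conditional mean $\mathcal B_n[V_n]/(N-n)$, where
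$$V_n=\mathcal S[1_n^cMY_nM].$$

Because $\eta_m-\eta_{m+1}=\rho/N$, we have $\sum_{m<n}\Psi_m^2(N\eta_m)^{-r}\lesssim(N\eta_n)^{-r}$ for $r=1,2$. Burkholder's inequality for the stopped martingale now gives, for $n\le\tau$,
$$Y_n=\sum_{m<n}\frac{\mathcal B_m[V_m]}{N-m}+O_\prec\Big(\frac1{N\eta_n}\Big).\tag{5.3}$$

*Step 3: the growth rate.* Write $V\preceq B$ if $\left(\begin{smallmatrix}B&V\\V^*&B\end{smallmatrix}\right)\ge0$. This relation is additive, is monotone in $B$, and is preserved by completely positive maps. If $V\preceq B$, $\Gamma B\Gamma^*\le B'$ and $\Gamma^*B\Gamma\le B'$, then $\Gamma V\Gamma\preceq B'$.

Let $|V|_*$ be the least $u$ with $V\preceq u\mathcal S[P]$. This is a norm on $\mathcal A$ comparable to $\|V\|/\rho$. Put $u_n=|Y_n|_*$. By (4.1), $MY_nM\preceq u_nP$. Therefore
$$V_n\preceq u_n\mathcal S[1_n^cP]\le u_n\operatorname{Im}Z_n,\qquad G_nV_nG_n\preceq u_n\operatorname{Im}G_n.$$
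It follows that
$$\mathcal B_n[V_n]\preceq u_n\mathcal S[1_n^cP+\operatorname{Im}G_n]=u_n(\mathcal S[P]+\operatorname{Im}Y_n)\le u_n(1+u_n)\mathcal S[P].\tag{5.4}$$
For $n<\tau$ we have $u_n\lesssim N^{-\epsilon/2}$. We also have the crude bound $\|\mathcal B_n[V_n]\|\lesssim(N-n)\rho\|Y_n\|/(N\eta)$. So (5.3) implies, with very high probability for all $n\le\tau$,
$$u_n\le\frac{N^{\xi/2}}{N\eta_n\rho}+\sum_{m<n}\beta_mu_m,\qquad\beta_m=\min\Big\{\frac{1+CN^{-\epsilon/2}}{N-m},\frac{C\rho}{N\eta}\Big\}.$$
Splitting the sum at $N-l=N\eta/\rho$ shows that $\sum_{m\le l<n}\beta_l\le\log(\eta_m/\eta_n)+C$. Gronwall's inequality gives
$$\|Y_n\|\lesssim\frac{N^{\xi/2}\log N}{N\eta_n},\qquad n\le\tau.$$
Hence with very high probability the process is never stopped. This proves the first claim.

*Step 4: individual blocks.* Fix $a\ne b$. The event that these are the last two indices is independent of $W$ and has probability $\sim N^{-2}$. The bounds at time $N-2$ therefore hold with very high probability conditionally on it. As in Step 2, Schur's formula and (1.2) show that the submatrix of $G$ indexed by $\{a,b\}$ is $(\hat M^{-1}-y)^{-1}$, where $\hat M=\operatorname{diag}(M_a,M_b)$ and $y\prec\Psi_N$. This matrix equals $\hat M+\hat My(1-\hat My)^{-1}\hat M$, which proves the second claim. ∎

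**Corollary 5.2.** *Let $(H,D)$ be in normal form and $G(z)=(H-zD)^{-1}$. With very high probability,*
$$\sup_{z\in\Omega}\|G(z)-s\|_{\max}\le N^{3\epsilon}\theta,\tag{5.5}$$
*and $\det(H-xD)$ has at most $N^{2\epsilon}$ zeros with $|x|\le N^\epsilon\theta^3$.*

*Proof.* Let $\eta=N^\epsilon\theta^3$. Lemma 4.3 and Proposition 5.1, with $\rho=\eta^{1/3}$, give with very high probability
$$\|G(i\eta)-s\|_{\max}\lesssim\eta^{1/3}.\tag{5.6}$$
The rest of the proof uses only (5.6) and $0<D\lesssim1$.

Write $G(z)=\sum_jv_jv_j^T/(t_j-z)$ with real vectors $v_j$ and real numbers $t_j$. For $z\in\Omega$ and $t\in\mathbb R$,
$$\Big|\frac1{t-z}-\frac1{t-i\eta}\Big|\lesssim N^{2\epsilon}\operatorname{Im}\frac1{t-i\eta}.$$
By Cauchy–Schwarz, $\|G(z)-G(i\eta)\|_{\max}\lesssim N^{2\epsilon}\|\operatorname{Im}G(i\eta)\|_{\max}$. This proves (5.5). The number of zeros in $[-\eta,\eta]$ is at most $2\eta\operatorname{Tr}(D\operatorname{Im}G(i\eta))\lesssim N\eta^{4/3}$. ∎

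## 6. Row replacement

Given $\mathcal S$, let $V$ have independent centred real Gaussian blocks $v_{ab}$, for all ordered pairs $(a,b)$, with $\mathbb E\,v_{ab}Bv_{ab}^T=\mathcal S_{ab}[B]$. Then $V^T$ has the law of $V$. The *Gaussian ensemble with self-energy $\mathcal S$* is $W^G=(V+V^T)/\sqrt2$.

**Lemma 6.1.** *If $(A+W,D)$ is in normal form and $\nu$ is admissible, then*
$$|\mathbb E\Delta_\nu(A+W,D)-\mathbb E\Delta_\nu(A+W^G,D)|\le N^{C\epsilon}\theta.$$

*Proof.* Take $W$ and $W^G$ independent. In step $j$, replace the blocks with $\max(a,b)=j$ by Gaussian ones. All intermediate matrices are in normal form. Two consecutive ones share the minor obtained by deleting the $j$-th block row and column. It suffices to show that each step costs $N^{C\epsilon}\theta/N$.

The resolvent of the minor is $\hat G=G-G_{\cdot j}G_{jj}^{-1}G_{j\cdot}$. By (5.5), $\Gamma(z)=\hat G(z)-s$ satisfies $\sup_\Omega\|\Gamma\|_{\max}\lesssim N^{3\epsilon}\theta$ with very high probability. Condition on a minor with this property, and let $w$ be the off-diagonal part of the $j$-th block row.

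By Schur's formula and the symmetry of $\nu$, $\Delta_\nu$ is the product of a unimodular function of the minor and
$$\exp\Big(-\frac12\int\operatorname{Tr}\log\big(1-s_j(y_0+y_1(z))\big)\,\nu(dz)\Big),\tag{6.1}$$
provided that the matrices
$$y_0=wsw^T-\mathcal S[s]_j-w_{jj},\qquad y_1(z)=zD_j+w\Gamma(z)w^T$$
are small. By (1.2) and a grid argument, both are at most $N^{C\epsilon}\theta$ on $\Omega$ with very high probability.

We may thus replace (6.1) by its Taylor polynomial of degree four in $(y_0,y_1)$. The error in expectation is $N^{C\epsilon}\theta^5=N^{C\epsilon}\theta/N$. When $y_1=0$, (6.1) equals $1$ by (3.1). So every nonconstant term contains a factor $y_1$, and hence a factor $z$ or $\Gamma$ of size $N^{C\epsilon}\theta$.

Expand the expectation of such a term in joint cumulants of the entries of $w$, whose number is even. A cumulant of order $r\ge2$ forces $r$ block indices to coincide. After summation over that index it contributes $O(N^{1-r/2})$. Partitions into pairs depend only on $\mathcal S$, so they agree for the two rows. In any other partition $\sum(r-2)\ge2$, so its contribution is at most $N^{C\epsilon}\theta/N$.

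Finally, $w_{jj}$ is centred and independent of $w$. Terms linear in it vanish, and terms of higher degree in it gain a factor $1/N$. ∎

## 7. Proof of Proposition 3.1: Gaussian interpolation near the cusp

In this section $H=s+\mathcal S[s]+W^G$, $D>0$, and $G(z)=(H-zD)^{-1}$. We fix an admissible $\nu$.

### 7.1. Replicas

Let $z_1,\dots,z_\ell\in\Omega$, and let $\phi^1,\dots,\phi^\ell$ be vectors of $KN$ variables each. Let $\mathbb W$ be the linear functional on polynomials in these variables given by Wick's rule with
$$\mathbb W[\phi^r(\phi^{r'})^T]=\delta_{rr'}G(z_r).$$
Write $\xi^TB\phi=\sum_r(\xi^r)^TB\phi^r$ and $\hat z=\operatorname{diag}(z_r)$, and put $\nu_0=\sum_r\delta_{z_r}$. Let $\partial_B$ be the derivative in $H$ along a symmetric matrix $B$. For a polynomial $F$ and a polynomial vector field $\xi$,
$$\partial_B\mathbb W[F]-\frac12\mathbb W[F]\int\operatorname{Tr}(G(z)B)\,\nu_0(dz)=-\frac12\mathbb W[F\,\phi^TB\phi],\tag{7.1}$$
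$$\mathbb W[\xi^T(H-\hat zD)\phi]=\mathbb W[\operatorname{div}\xi].\tag{7.2}$$
If the matrices $H-z_rD$ are replaced by positive definite ones, these are elementary identities for Gaussian integrals. They are rational in those matrices, so they hold in general.

Every polynomial used below is a sum over replica indices $r_1,\dots,r_m$ of an expression in the $z_{r_i}$ and $\phi^{r_i}$ that does not depend on $\ell$. Each Wick pairing identifies some of these indices and leaves the others free. Therefore
$$\mathbb W[F]=\sum_{k\le m}\int F_k\,d\nu_0^{\otimes k}$$
with continuous symmetric kernels $F_k$ that do not depend on $\nu_0$.

These kernels are unique. Indeed, if $\nu_0=\sum_{i\le k}n_i\delta_{z_i}$ with distinct $z_i$, then $\mathbb W[F]$ is a polynomial in the multiplicities. Its coefficient of $n_1\cdots n_k$ is $k!F_k(z_1,\dots,z_k)$.

We *define* $\mathbb W_\nu[F]$ by the same formula with $\nu$ in place of $\nu_0$. By uniqueness of the kernels, (7.1) and (7.2) remain true for $\mathbb W_\nu$ and $\nu$, for each fixed $H$. This step involves only polynomial identities, and no expectation is continued analytically.

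Put $\mathbf E[F]=\mathbb E\big[\Delta_\nu\mathbb W_\nu[F]\big]$. Since $\nu$ is invariant under conjugation, (7.1) becomes
$$\partial_B\big(\Delta_\nu\mathbb W_\nu[F]\big)=-\tfrac12\Delta_\nu\mathbb W_\nu[F\,\phi^TB\phi].\tag{7.3}$$

Collect the variables at site $a$ into $\phi_a\in\mathbb R^\ell\otimes\mathbb R^K$, and set
$$Q_a=\phi_a\phi_a^T,\qquad\delta_a=Q_a-1\otimes s_a.$$
Thus $\delta\in\mathbb C^{\ell\times\ell}\otimes\mathcal A$. The maps $\mathcal S,\mathcal L,\Pi$ and $\langle\cdot\rangle$ act on the second factor, and $\operatorname{tr}$ denotes the trace on the first. For fixed $\xi$ and $\phi$, the definition of $W^G$ gives
$$\operatorname{Cov}(\xi^TW^G\phi,\ \phi^TW^G\phi)=2\,\xi^T\mathcal S[Q]\phi.\tag{7.4}$$

Now let $(\mathcal S,D)$ depend smoothly on a parameter $t$, with $s$ fixed, so that $\dot A=\dot{\mathcal S}[s]$. Gaussian interpolation, (7.3) and (7.4) give
$$\frac d{dt}\mathbb E\Delta_\nu=\frac N2\mathbf E\operatorname{tr}\Big[-\langle\dot{\mathcal S}[s]Q\rangle+\frac12\langle Q\dot{\mathcal S}[Q]\rangle+\hat z\langle\dot DQ\rangle\Big].$$
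Insert $Q=s+\delta$. The terms without $\delta$ are multiples of $\operatorname{tr}1$ and $\operatorname{tr}\hat z$, and they contribute zero by (3.1). Hence
$$\frac d{dt}\mathbb E\Delta_\nu=\frac N2\mathbf E\operatorname{tr}J,\qquad J=\frac12\langle\delta\dot{\mathcal S}[\delta]\rangle+\hat z\langle\dot D\delta\rangle.\tag{7.5}$$

### 7.2. Loop equations

A *letter* at site $a$ is one of the $K^2$ entries of $\delta_a$. It is an $\ell\times\ell$ matrix. A *word* is an expression
$$N^{-m}\sum_{a_1,\dots,a_m}c(a_1,\dots,a_m)\,u(a_1,\dots,a_m).$$
Here $u$ is a product, in a fixed order, of $m'$ factors $\hat z$ and of one letter at each $a_i$. The kernel $c$ is deterministic, with $|c|\lesssim\theta^e$ for some $e\ge0$. The *order* of the word is $m+3m'+e$.

All sums of words below have a bounded number of terms, of bounded length. From now on $O_j$ denotes a sum of words of order at least $j$. We write $F\equiv F'$ if $F-F'$ is a sum of words in each of which one letter has been replaced by an entry of $\mathcal R(\delta,\hat z)$ at the same site, with $\mathcal R$ as in (4.5).

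**Lemma 7.1.** *Suppose that $D\lesssim1$, that (5.5) holds with very high probability, and that $\sup_\Omega\|G\|$ has $L^p$ norms $O_p(N^C)$. If $F\equiv O_5$, then*
$$|N\,\mathbf E\operatorname{tr}F|\le N^{C\epsilon}\theta.$$

*Proof.* We first bound a word of order $j$ whose factors are distributed among one or two traces. Fix its sites and apply Wick's rule on the event (5.5). Each term has $m$ contractions, of two kinds.

- A contraction within one letter combines with $-s$ to give an entry of $G-s$.
- A contraction between letters at sites $a_i$ and $a_{i'}$ gives an entry of $G_{a_ia_{i'}}$. This is $O(N^{3\epsilon}\theta)$ if the sites differ, and $O(1)$ otherwise.

If the sites take $m-k$ distinct values, at most $2k$ contractions join different letters at equal sites. Such tuples form a fraction $O(N^{-k})=O(\theta^{4k})$ of all tuples. Each free replica index costs at most $N^\epsilon$, and each factor $\hat z$ contributes at most $N^\epsilon\theta^3$. The complement of (5.5) is negligible by the moment bound. So $\mathbf E$ of the expression is at most $N^{C\epsilon}\theta^j$. For $j=5$ this is the required bound, since $N\theta^5=\theta$.

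It remains to treat a word containing $\mathcal R$. By cyclicity its trace has the form $\operatorname{tr}\langle U\mathcal Rs\rangle$. Here $U_a$ is a word in the remaining $m-1$ sites, with a kernel depending on $a$, tensored with a bounded $K\times K$ matrix.

Apply (7.2) to $\xi_a=U_a^T\phi_a$. Gaussian integration by parts, (7.3) and (7.4) give $\mathbf E[\xi^TW^G\phi]=-\mathbf E[\xi^T\mathcal S[Q]\phi]$. Differentiating the explicit factor $\phi_a$ in $\xi_a$ gives $N\operatorname{tr}\langle U\rangle$. In view of (4.5), we obtain the exact loop equation
$$N\,\mathbf E\operatorname{tr}\langle U\mathcal Rs\rangle=\mathbf E\sum_a\sum_{I,I'}\phi_{a,I'}\frac{\partial(U_a)_{I'I}}{\partial\phi_{a,I}},\tag{7.6}$$
where $I,I'$ run over the $\ell K$ coordinates at a site.

The derivative forces one of the $m-1$ sites in $U_a$ to equal $a$. So $m-1$ summations remain, with weight $N^{-(m-1)}$. The differentiated letter is replaced by an entry $Q'$ of $Q_a=\delta_a+s_a$. If that letter stood between products $u_1$ and $u_2$, the resulting terms have the forms
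$$\operatorname{tr}(u_1)\operatorname{tr}(Q'u_2)\qquad\text{and}\qquad\operatorname{tr}(u_1Q'u_2^T).$$
The transpose of a letter is again a letter. By the first part of the proof, every term containing a letter or a factor $\hat z$ is at most $N^{C\epsilon}\theta$. The remaining terms are multiples of $\operatorname{tr}1$ or $(\operatorname{tr}1)^2$, and they vanish by (3.1). ∎

Suppose that $(H,D)$ is in normal form. The identities (4.6) and (4.7) hold for the present $\delta$, with $z$ replaced by $\hat z$ and with the $\ell\times\ell$ matrix $q=\langle f\delta\rangle$.

Substituting (4.6) for a letter of a word produces words again. Indeed, $\mathcal L_\perp^{-1}\Pi$ is symmetric and bounded on $\mathcal A$, so it can be moved onto the kernel. Also, $\mathcal S[\delta]_a$ is an average of letters with a bounded kernel. The calculation leading to (4.8) therefore gives, inside any word,
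$$\delta\equiv qf+q^2X+O_3,\qquad d\,\hat z\equiv\omega q-\kappa q^3+O_4.\tag{7.7}$$

### 7.3. Removing the variance profile

Let $(H,D)$ be a Gaussian pair in normal form. For $0\le t\le1$, keep $s$ and $f$ fixed and define
$$\mathcal S_t[Y]=(1-t)\mathcal S[Y]+(t+e_t)f\langle fY\rangle,\qquad D_t=(\kappa_t/\kappa)^{1/4}\big((1-t)D+t\,d\,f\big),\tag{7.8}$$
where
$$e_t=\omega\big(1-t-\sqrt{\kappa_t/\kappa}\big).$$
This definition is not circular, because $\mathcal L_{t,\perp}$, $X_t$ and $\kappa_t$ do not depend on $e_t$.

**Lemma 7.2.** *The Gaussian pairs $(H_t,D_t)$ given by (7.8) are in normal form, uniformly in $t$, with constant parameters. Moreover,*
$$|\mathbb E\Delta_\nu(H_0,D_0)-\mathbb E\Delta_\nu(H_1,D_1)|\le N^{C\epsilon}\theta.$$

*Proof.* On the range of $\Pi$ we have $\mathcal L_{t,\perp}[Y]=sYs-(1-t)\Pi\mathcal S[Y]$. For $t\le c$, with a small constant $c$, the bounds $\|\mathcal L_{t,\perp}^{-1}\|\lesssim1$ and $\kappa_t\sim1$ follow by perturbation from $t=0$.

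Let $t\ge c$. The map $Y\mapsto sYs$ is an isometry for $\|\cdot\|_2$, so Lemma 4.2 gives $\|Y\|_2\lesssim\|\mathcal L_{t,\perp}[Y]\|_2$. Since $\|\mathcal S[Y]\|\lesssim\|Y\|_2$, the same inequality holds in operator norm. The calculation behind (4.4) gives
$$\kappa_t=\|X_t\|_2^2-(1-t)^2\|\mathcal S[X_t]\|_2^2+O(\theta^2)\gtrsim1,$$
because $\|X_t\|_2\gtrsim\|\Pi[sf^2]\|_2\gtrsim1$.

Thus $\kappa_t\sim1$ and $|\dot\kappa_t|\lesssim1$ on $[0,1]$. It follows that $e_0=0$ and $|\dot e_t|\lesssim\theta^2$. In particular $t+e_t\ge0$, so $\mathcal S_t$ is a self-energy. Also $\|\dot{\mathcal S}_t[f]\|\lesssim\theta^2$, so (4.2) holds for all $t$. Finally,
$$\omega_t=\omega\sqrt{\kappa_t/\kappa},\qquad d_t=d(\kappa_t/\kappa)^{1/4},$$
so the parameters (4.3) are constant.

We now drop the index $t$. Differentiating the definitions gives $\dot\omega=-\langle f\dot{\mathcal S}[f]\rangle$ and $\dot\kappa=2\langle X\dot{\mathcal S}[X]\rangle$. Insert $\delta=qf+\Pi[\delta]$ in (7.5). The mixed terms in $\langle\delta\dot{\mathcal S}[\delta]\rangle$ are $\equiv O_5$, since $\|\dot{\mathcal S}[f]\|\lesssim\theta^2$. By (7.7),
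$$J\equiv-\frac{\dot\omega}2q^2+\frac{\dot\kappa}4q^4+\frac{\dot d}d(\omega q^2-\kappa q^4)+O_5,$$
that is,
$$J\equiv-\frac{d^2}2\,\partial_t\Big(\frac\omega{d^2}\Big)\,q^2+\frac{d^4}4\,\partial_t\Big(\frac\kappa{d^4}\Big)\,q^4+O_5.\tag{7.9}$$
Both derivatives vanish, because $\omega/d^2=\theta^2\hat\alpha\hat\gamma^{-2}$ and $\kappa/d^4=\hat\gamma^{-4}$. Corollary 5.2 and the bound $\|G\|\lesssim N$ on $\Omega$ allow us to apply Lemma 7.1 to (7.5). ∎

### 7.4. Comparing deformed GOE matrices

From now on $K=1$, and the dimension is only required to be comparable to $N$. This changes only constants in Proposition 5.1 and Lemma 7.1.

Let $b$ be a real diagonal matrix with nonzero entries, and put
$$s=\operatorname{sgn}b,\qquad f=|b|,\qquad\mu_j=\langle b^j\rangle,\qquad\omega=1-\mu_2,\qquad\kappa=\mu_4.$$
Let $\mathcal W$ be a GOE matrix with off-diagonal variance $1/N$. We call
$$H=s+f^{1/2}(\mathcal W+\mu_1)f^{1/2},\qquad D=d\,f$$
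a *deformed GOE pair* if $\|b\|\lesssim1$, $|\omega|+|\mu_3|\lesssim\theta^2$ and $d\sim1$. Its self-energy is $Y\mapsto f\langle fY\rangle$, and $\kappa\sim1$ by Cauchy–Schwarz. Its parameters are again defined by (4.3). No lower bound on $f$ is assumed, and this is what lets us change the dimension.

**Lemma 7.3.** *The conclusions of Corollary 5.2 hold for deformed GOE pairs. If the parameters of two such pairs differ by $O(\theta)$, then their values of $\mathbb E\Delta_\nu$ differ by at most $N^{C\epsilon}\theta$.*

*Proof.* The matrix $\tilde G(z)=f^{1/2}G(z)f^{1/2}$ is the resolvent of $b^{-1}+\mu_1+\mathcal W$ at the point $d\,z$. For $z\in\mathbb H$, the corresponding Dyson equation is solved by $\tilde M=b(1-bu)^{-1}$ if $u\in\mathbb H$ satisfies
$$d\,z=u-\langle b^2u(1-bu)^{-1}\rangle=\omega u-\mu_3u^2-\kappa u^3+O(|u|^4).$$
For $z=i\eta$ with $\eta=N^\epsilon\theta^3$, Rouché's theorem gives a solution $u=i(d\eta/\kappa)^{1/3}(1+o(1))$. Proposition 5.1 then applies with $\rho=\eta^{1/3}$. Since $f^{-1}\tilde M=s+O(\rho)$, it gives (5.6), and hence the conclusions of Corollary 5.2.

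With $B=\mathcal W+\mu_1-d\,z$ we also have
$$G=s-sf^{1/2}(B-B\tilde GB)f^{1/2}s.$$
This gives the moment bound required in Lemma 7.1, uniformly in $f$.

Let the two pairs correspond to $b'$ and $b''$. For $0<t<\pi/2$, put
$$b_t=r_t\,(b'\cos t\oplus b''\sin t).$$
Interpolate the parameters $\hat\alpha_t$ and $\hat\gamma_t$ linearly between those of the two pairs. Choose $r_t>0$ and $d_t$ so that
$$\mu_2+\hat\alpha_t\theta^2\sqrt{\mu_4}=1,\qquad d_t=\hat\gamma_t\mu_4^{1/4}.$$
The left side of the first equation is homogeneous of degree two in $r_t$. Hence $r_t,d_t\sim1$ have bounded derivatives, and $r_t=1$ at both ends. Moreover $|\mu_3|+|\dot\mu_3|\lesssim\theta^2$.

These are deformed GOE pairs. At either end, one summand of $H_t-zD_t$ becomes a constant sign matrix. By bounded convergence, $\mathbb E\Delta_\nu$ therefore tends to its values for the two given pairs.

Return to the replica variables and put $u=\langle f\delta\rangle+d\,\hat z$. Now $\mathcal R_a=\delta_a-f_au-b_au\delta_a$. Iterating this relation gives
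$$\delta_a\equiv f_a(u+b_au^2+b_a^2u^3)+O_4,\qquad d\,\hat z\equiv\omega u-\kappa u^3+O_4.$$
By cyclicity, $J$ in (7.5) has the same trace as
$$u\langle\dot f\delta\rangle+\dot d\,\hat z\langle f\delta\rangle\equiv\frac{\dot\mu_2}2u^2+\frac{\dot\mu_3}3u^3+\frac{\dot\mu_4}4u^4+\frac{\dot d}d(\omega u^2-\kappa u^4)+O_5.$$
The cubic term is $O_5$. The rest is the right side of (7.9) with $u$ in place of $q$. It is also $O_5$, because $\partial_t(\omega/d^2)=O(\theta^3)$ and $\partial_t(\kappa/d^4)=O(\theta)$. Lemma 7.1 finishes the proof. ∎

*Proof of Proposition 3.1.* Put $v=1-\alpha n^{-1/2}$. The pair $(U_\alpha^{(n)},(N/n)^{3/4})$ is a deformed GOE pair with $b=\pm(vN/n)^{1/2}$. Its parameters are $\hat\gamma=1/v$ and $\hat\alpha=\alpha/v$. For $H=U_\alpha^{(N)}$, the proposition therefore follows from Lemma 7.3.

For general $H$, pass to the normal form of Lemma 4.4. Corollary 5.2 bounds the number of eigenvalues near the cusp. Lemma 6.1 replaces $W$ by $W^G$, and Lemma 7.2 replaces the resulting pair by $(H_1,D_1)$.

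The self-energy of $H_1$ is $Y\mapsto(1-\omega_1)f\langle fY\rangle$. So $(H_1,D_1)$ is a deformed GOE pair of dimension $KN$ with $b=(1-\omega_1)^{1/2}sf$. Since $X_1=\Pi[sf^2]$, we have $\kappa_1=\mu_4+O(\theta^2)$. As a deformed GOE pair it thus has parameters $1+O(\theta^2)$ and $\alpha+O(\theta^2)$. Lemma 7.3 compares it with the reference ensemble. ∎

## Appendix A. Proof of Corollary 2.5

We take $\mathcal S_{ab}[Y]=N^{-1}\sum_{j\ge1}B_jYB_j$ for all $a,b$. All blocks of $M(z)$ are then equal and independent of $N$, and we identify $M$ with one block.

The hypothesis on $\varrho$ gives $\operatorname{Tr}\operatorname{Im}M(\mathfrak c+i\eta)=(1+o(1))\gamma^{4/3}\eta^{1/3}$ as $\eta\to0$. By (2.2), $M(\mathfrak c+i\eta)$ is bounded, so Assumption B holds. It also converges to an invertible real symmetric matrix $M_*$ with
$$M_*(B_0-\mathfrak c)=1+\sum_{j\ge1}(M_*B_j)^2.$$

Suppose that a nonzero proper subspace $V\subset\mathbb C^K$ is invariant under all $M_*B_j$ with $j\ge1$. Then it is invariant under $M_*(B_0-\mathfrak c)$ as well. The subspaces $U=M_*V^\perp$ and $V$ contradict indecomposability, so no such $V$ exists.

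Apply all products of between $1$ and $K$ of the matrices $M_*B_j$ to a vector $v\ne0$. The resulting vectors span an invariant subspace. It is nonzero, since otherwise $\mathbb Cv$ would be invariant. Hence it is $\mathbb C^K$.

With $\Phi_*[Y]=\sum_{j\ge1}M_*B_jYB_jM_*$, this means that $\sum_{l=1}^K\Phi_*^l[vv^*]>0$. By compactness, $\sum_{l=1}^K\Phi_*^l[Y]\ge c\operatorname{Tr}Y$ for all $Y\ge0$. Since $M_0\to M_*$, Assumption C holds for large $N$.

Finally, the inverse function $z(m)$ does not depend on $N$, and neither do the coefficients in (2.3). The bounds in Proposition 2.2 then force $\mathfrak b=\mathfrak c$ and $\alpha=0$. The asymptotics of $\operatorname{Im}M$ identify $\gamma$, and Theorem 2.3 applies. ∎

## References

[1] O. Ajanki, L. Erdős, T. Krüger, *Universality for general Wigner-type matrices*, Probab. Theory Related Fields 169 (2017).

[2] O. Ajanki, L. Erdős, T. Krüger, *Quadratic vector equations on complex upper half-plane*, arXiv:1506.05095.

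[3] J. Alt, L. Erdős, T. Krüger, *The Dyson equation with linear self-energy: spectral bands, edges and cusps*, Doc. Math. 25 (2020).

[4] J. Alt, L. Erdős, T. Krüger, Y. Nemish, *Location of the spectrum of Kronecker random matrices*, arXiv:1706.08343.

[5] F. Benaych-Georges, A. Knowles, *Lectures on the local semicircle law for Wigner matrices*, arXiv:1601.04055.

[6] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[7] E. Brézin, S. Hikami, *Universal singularity at the closure of a gap in a random matrix theory*, Phys. Rev. E 57 (1998).

[8] E. Brézin, S. Hikami, *Characteristic polynomials of random matrices at edge singularities*, arXiv:math-ph/0004018.

[9] G. Cipolloni, L. Erdős, H. C. Ji, *Non-Hermitian spectral universality at critical points*, preprint (2024).

[10] G. Cipolloni, L. Erdős, T. Krüger, D. Schröder, *Cusp universality for random matrices II: the real symmetric case*, arXiv:1811.04055.

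[11] S. F. Edwards, R. C. Jones, *The eigenvalue spectrum of a large symmetric random matrix*, J. Phys. A 9 (1976).

[12] L. Erdős, J. Henheik, V. Riabov, *Cusp universality for correlated random matrices*, arXiv:2410.06813.

[13] L. Erdős, T. Krüger, D. Schröder, *Cusp universality for random matrices I: local law and the complex Hermitian case*, arXiv:1809.03971.

[14] A. Guionnet, J. Huang, X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.

[15] J. W. Helton, I. Klep, J. Volčič, *Factorization of noncommutative polynomials and Nullstellensätze for the free algebra*, arXiv:1907.04328.

[16] J. W. Helton, R. Rashidi Far, R. Speicher, *Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints*, Int. Math. Res. Not. (2007).

[17] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields 175 (2019).

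[18] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, arXiv:2412.20263.

[19] J. O. Lee, K. Schnelli, *Edge universality for deformed Wigner matrices*, Rev. Math. Phys. 27 (2015).

[20] D.-Z. Liu, G. Zou, *Edge universality for inhomogeneous random matrices II: Markov chain comparison and critical statistics*, arXiv:2604.20215.

[21] N. S. Pillai, J. Yin, *Universality of covariance matrices*, Ann. Appl. Probab. 24 (2014).

[22] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
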